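\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,total={6.5in,10in}]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
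\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\hT}{\hat{\mathcal{T}}}
\newcommand{\hH}{\hat H}
\newcommand{\rot}{\mathfrak{R}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{Dirac cones and universal conductivity in incommensurate\\ twisted bilayer graphene}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In incommensurate twisted bilayer graphene, Umklapp scattering connects the Dirac points up to arbitrarily small errors. Jauslin and Mastropietro \cite{JM} proved that the Dirac cones survive when the interlayer coupling $\lambda$ is perturbatively small, and asked what happens at stronger coupling. We treat the moir\'e regime, in which the twist angle $\theta$ is small and $\lambda/\theta$ is of order one. We prove that whenever the Bistritzer--MacDonald model is a Dirac semimetal, the tight-binding model is one too, at arbitrarily low energies and for all angles outside an exponentially small set. It has exact Dirac points at charge neutrality, a quadratic integrated density of states, and conductivity $e^2/4\hbar$ per spin. For chiral tunneling this covers every non-magic value of $\lambda/\theta$. The proof repeats the derivation of the continuum model in \cite{QKLW} on infinitely many scales.
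\end{abstract}

\section{Introduction}
\subsection{Overview}
Two graphene sheets with a relative twist $\theta$ form a periodic crystal for only countably many $\theta$. At all other angles, twisted bilayer graphene (TBG) has no Bloch bands, and its low-energy behavior is usually inferred from the periodic continuum model of Bistritzer and MacDonald (BM) \cite{BM}. That model depends on $\theta$ and on the interlayer coupling $\lambda$ through the ratio $\alpha\approx\lambda/\theta$. In a wide range of parameters it predicts a semimetal, whose bands touch at Dirac cones with a renormalized velocity.

The BM model omits Umklapp processes whose momentum transfer is of order $1/\theta$ or larger. These processes are weak, but they connect the Dirac points up to arbitrarily small mismatches, and so they create small divisors. At commensurate angles they can destroy the cones \cite{Mele}. At incommensurate angles, simulations find that quasi-periodicity changes the low-energy phase near magic angles \cite{Fu,Gon}. The known derivations of the BM model cannot decide whether the cones survive, because at fixed $\theta$ their error is positive, while the question concerns arbitrarily small energies.

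Jauslin and Mastropietro \cite{JM} proved that the cones do survive for Diophantine angles when $\lambda$ is small enough for an expansion in powers of $\lambda$ to converge. They posed the problem of deciding whether Umklapp terms drive a transition outside that regime. We solve this problem for small angles and $\alpha$ of order one, at every $\alpha$ for which the BM model is itself a semimetal.

\subsection{Main results}
Let $H$ be the tight-binding Hamiltonian \eqref{eq:H}, and write
\[
\eps:=2\sin(\theta/2),\qquad \lambda=\alpha\eps .
\]
We call $\alpha$ \emph{semimetallic} if the BM bands reach zero energy only at the moir\'e Dirac points, and form a simple cone there (Definition \ref{def:sm}). We call $\theta$ \emph{non-resonant} if it satisfies the weak Diophantine condition \eqref{eq:NR}. The resonant angles in $(0,\theta_0)$ have measure at most $C\exp(-c/\sqrt{\theta_0})$, and $\pi/N$ is non-resonant for every large integer $N$.

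Suppose that $\alpha$ is semimetallic and that $\theta$ is small and non-resonant. \emph{With $\theta$ and $\lambda$ held fixed}, we prove that there are an energy $E_D$ and a velocity $v>0$ with the following properties.
\begin{enumerate}
\item $H$ has four exact Dirac points at energy $E_D$, with quasi-periodic Bloch waves. Near each of them, the Green's function is asymptotic to that of a massless Dirac operator with velocity $v$ (Theorem \ref{thm:dirac}).
\item The integrated density of states per unit area satisfies
\[
N(E_D+E)=\frac{2}{|\Gamma|}+\frac{E|E|}{\pi v^2}+O(|E|^{5/2}),
\]
where $|\Gamma|$ is the area of the monolayer unit cell. In particular, $E_D$ is the Fermi level of the neutral bilayer (Theorem \ref{thm:ids}).
\item The zero-temperature Kubo conductivity at neutrality tends to $\frac14$ at low frequency, in units of $e^2/\hbar$ per spin. This value does not depend on $\theta$, $\lambda$ or the hopping functions (Theorem \ref{thm:cond}).
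\end{enumerate}
Proposition \ref{prop:sm} verifies the hypothesis on $\alpha$ in an explicit interval for arbitrary tunneling. It also verifies it at every non-magic $\alpha$, however large, for chiral and sufficiently nearly chiral tunneling.

Our starting point is the method of Quinn, Kong, Luskin and Watson \cite{QKLW}. They Taylor expand the hopping functions at the Dirac points, use the rotation symmetry to fix the form of the expansion, and use the decay of the hopping in momentum space to discard the remaining terms. We observe that this reduction can be repeated. An exact Schur complement onto the momenta within distance $\delta$ of a Dirac point is again a system of Dirac cones, coupled by a hopping that decays in momentum space. The BM model supplies the first step, with no expansion in $\alpha$. At each later step, symmetry leaves only a shift of the energy and a renormalization of the cone, while non-resonance makes the coupling between the remaining cones weaker.

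\subsection{Structure of paper}
Section \ref{sec:tb} defines the tight-binding model and its observables. Section \ref{sec:eff} introduces the continuum model and states the three theorems. Section \ref{sec:sym} collects the symmetries that protect the cones, and Section \ref{sec:conc} lists some remaining questions. The theorems are proved in Appendix \ref{app:proofs}. Appendix \ref{app:ex} gives examples of angles and couplings to which they apply.

\subsection{Related literature}
The closest result is that of \cite{JM}, which builds on work of Mastropietro on Weyl semimetals \cite{Mas}. It gives the asymptotics of the two-point function when $|\lambda|$ is below a power of the Diophantine constant, with counterterms that fix the positions of the Dirac points. We share with these papers the idea that small divisors are far apart, so that the decay of the hopping compensates for them. Our theorems reach couplings at which the velocity is strongly renormalized, including couplings beyond magic angles. They need no counterterms, and they also determine the filling, the density of states and the conductivity. They do not contain the result of \cite{JM}, which allows large angles and a model with less symmetry.

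The BM dynamics were justified on long finite time intervals in \cite{WKML}, to higher order in \cite{QKLW,BCMQ}, and with relaxation in \cite{KLW}. Smoothed densities of states were compared in \cite{QWM}. For Dirac cones within the BM model itself, see \cite{TKV,BEWZ,BQTWY} and the appendix by Yang and Tao in \cite{Zw}. The universal conductivity of a free Dirac cone goes back to \cite{LFSG}. Universality for periodic graphene with weak interactions was proved in \cite{GMP}.

We borrow several tools. The momentum-space representation is that of \cite{MCLO}, and the Kubo formula for incommensurate layers is developed in \cite{CCL}. Elimination of non-resonant sites scale by scale is classical for quasi-periodic operators \cite{FSW}; see \cite{CSZ} for a recent form based on Schur complements. Improving a linear approximation at each scale is familiar from homogenization \cite{AL}.

\subsection{Notation}
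\begin{itemize}
\item $A^\dagger$ is the adjoint of $A$. If $j\in\{1,2\}$ is a layer, then $j':=3-j$.
\item $\rot_\phi$ is the rotation by $\phi$, $p^\perp:=\rot_{\pi/2}p$, $\mathfrak m:=\diag(1,-1)$, and $\langle p\rangle:=(1+|p|^2)^{1/2}$.
\item $\omega:=e^{2\pi i/3}$, $\Lambda:=\diag(\omega,\bar\omega)$, and $\sigma_1$ is the first Pauli matrix.
\item For $w\in\C$ and $k\in\C^2$, we set $L_w(k):=\begin{pmatrix}0&w(k_1-ik_2)\\ \bar w(k_1+ik_2)&0\end{pmatrix}$ and $L:=L_1$.
\end{itemize}

\section{Tight-binding models}\label{sec:tb}
\subsection{Monolayer}
Let $\cR$ be the lattice generated by $(\pm\frac12,\frac{\sqrt3}2)$, with unit cell $\Gamma$, reciprocal lattice $\cR^*$ and Brillouin zone $\Gamma^*$. The atoms lie at $\cR+\tau^\sigma$, $\sigma\in\{A,B\}$, where $\tau^A=-\tau^B=(0,1/\sqrt3)$. Set $K:=\frac{4\pi}3(1,0)$. The sets $\cR^*$, $K+\cR^*$ and $-K+\cR^*$ partition $|K|\cR$. A hopping function $h$ has the Bloch matrix
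\[
\tilde h^{\sigma\sigma'}(p):=\sum_{r\in\cR+\tau^\sigma-\tau^{\sigma'}}h(r)e^{-ip\cdot r}.
\]
For $m\in\cR^*$, it satisfies
\begin{equation}\label{eq:um}
\tilde h(p+m)=u_m^\dagger\tilde h(p)u_m,\qquad u_m:=\diag(e^{im\cdot\tau^A},e^{im\cdot\tau^B}).
\end{equation}

\begin{assumption}\label{ass:h}
The function $h$ is real, radial and exponentially decaying. For some $E_0\in\R$ we have $\tilde h(K+p)=E_0+L(p)+O(|p|^2)$. If $p\notin\pm K+\cR^*$, then $\tilde h(p)-E_0$ has one positive and one negative eigenvalue.
\end{assumption}

By \cite[Theorem 2.1]{QKLW}, the expansion at $K$ only says that the monolayer velocity is nonzero and has been normalized to one. The nearest-neighbor model is an example. The assumption implies that
\begin{equation}\label{eq:mono}
|(\tilde h(p)-E_0)u|\ge c\dist(p,\pm K+\cR^*)\,|u|,\qquad p\in\R^2,\ u\in\C^2.
\end{equation}

\subsection{Bilayer}
Let $0<\theta<1$, $\rho_1:=\rot_{-\theta/2}$ and $\rho_2:=\rot_{\theta/2}$, so that $(\rho_2-\rho_1)p=\eps p^\perp$. Set $K_j:=\rho_jK$, $\cR_j^*:=\rho_j\cR^*$, $\Gamma_j^*:=\rho_j\Gamma^*$ and $\tilde h_j(p):=\tilde h(\rho_j^{-1}p)$. Sublattice $\sigma$ of layer $j$ is $\rho_j(\cR+\tau^\sigma)+\mathfrak d_j$, where the shifts $\mathfrak d_j\in\R^2$ are arbitrary. For atoms $r,r'$ on sublattices $\sigma,\sigma'$, define
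\begin{equation}\label{eq:H}
H(r,r'):=\begin{cases}h(r-r')&\text{if they are in the same layer},\\ \lambda g^{\sigma\sigma'}(r-r')&\text{otherwise}.\end{cases}
\end{equation}

\begin{assumption}\label{ass:g}
We have $g^{AA}=g^{BB}=g_0$ and $g^{AB}=g^{BA}=g_1$, where $g_0,g_1$ are real, radial and continuous. For some $\kappa>0$, the Fourier transform $\hat g(p)=\int e^{-ip\cdot r}g(r)\,dr$ is holomorphic in $|\Im p|<\kappa$, and satisfies $\norm{\hat g(p)}\le Ce^{-\kappa|p|}$ there.
\end{assumption}

The tunneling is called \emph{chiral} if $g_0=0$. As in \cite{JM}, and unlike in \cite{QKLW}, the profile $g$ does not depend on $\eps$.

\begin{definition}
The angle $\theta$ is \emph{non-resonant} if
\begin{equation}\label{eq:NR}
\dist(\rot_\theta R,\cR)\ge e^{-\sqrt{|R|}}\qquad\text{for all }R\in\cR\text{ with }|R|>\frac1{2\eps}.
\end{equation}
\end{definition}

For $|R|\le1/(2\eps)$, the distance in \eqref{eq:NR} equals $\eps|R|$. A non-resonant angle is therefore incommensurate, and $\cR_1^*\cap\cR_2^*=\{0\}$.

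\begin{proposition}\label{prop:NR}
The resonant angles in $(0,\theta_0)$ have measure at most $Ce^{-c/\sqrt{\theta_0}}$. For every sufficiently large integer $N$, the angle $\pi/N$ is non-resonant.
\end{proposition}

The proof is in Appendix \ref{app:ex}. From now on, $\theta$ is non-resonant.

\subsection{Momentum space and observables}
Let $X:=\{1,2\}\times\cR^*$. We call its elements \emph{sites}, and write $o_j:=(j,0)$ and $o:=o_1$. The operator $\hH(q)$ on $\ell^2(X;\C^2)$ is defined by its nonzero blocks
\begin{equation}\label{eq:fiber}
\begin{gathered}
\hH(q)_{(j,m),(j,m)}:=\tilde h_j\big(q-(-1)^j\eps m^\perp\big),\\
\hH(q)_{(1,m),(2,m')}=\hH(q)_{(2,m'),(1,m)}:=\frac{\lambda}{|\Gamma|}\,u_{m+m'}\,\hat g(q+\rho_2m+\rho_1m')\,u_{m+m'}^\dagger .
\end{gathered}
\end{equation}
It is bounded and holomorphic in $q$ on a strip around $\R^2$, and it is self-adjoint for real $q$. Let $J:=i[H,r_1]$ be the current operator, and let $\hat J:=\partial_{q_1}\hH$. The trace per unit area and its counterpart in momentum space are
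\[
\cT(A):=\lim_{t\to\infty}\frac1{\pi t^2}\sum_{|r|<t}A(r,r),\qquad
\hT(A):=\frac1{(2\pi)^2}\sum_{j}\int_{\Gamma_j^*}\tr A(q)_{o_j,o_j}\,dq .
\]

\begin{lemma}\label{lem:fiber}
To the site $(j,m)$ and sublattice $\sigma$, associate the plane wave on sublattice $\sigma$ of layer $j$ given by
\begin{equation}\label{eq:wave}
r\mapsto e^{-im\cdot\tau^\sigma}e^{iq\cdot r+i\rho_{j'}m\cdot(r-\mathfrak d_{j'})}.
\end{equation}
On $\ell^1$ combinations of these waves, $H$ and $J$ act by the matrices $\hH(q)$ and $\hat J(q)$. For continuous $f_1,f_2$,
\[
\cT(f_1(H))=\hT(f_1(\hH)),\qquad \cT(f_1(H)Jf_2(H)J)=\hT(f_1(\hH)\hat Jf_2(\hH)\hat J).
\]
\end{lemma}
\begin{proof}
The intralayer blocks follow from \eqref{eq:um}. By Poisson summation, the interlayer hopping sends the wave $e^{ip\cdot r}$ on sublattice $\sigma'$ of layer $j'$ to
\[
\frac\lambda{|\Gamma|}\sum_{m\in\cR^*}\hat g^{\sigma\sigma'}(p+\rho_{j'}m)\,e^{-im\cdot\tau^{\sigma'}-i\rho_{j'}m\cdot\mathfrak d_{j'}}\,e^{i(p+\rho_{j'}m)\cdot r}
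\]
on sublattice $\sigma$ of layer $j$. Taking $p=q+\rho_jm'$ gives \eqref{eq:fiber}. To obtain $J$, we multiply each hopping function by $-ir_1$, which differentiates its Fourier transform.

Let $A$ be a polynomial in $H$ and $J$. The delta function at an atom $r$ of layer $j$ is the average over $q\in\Gamma_j^*$ of $e^{-iq\cdot r}$ times the wave with $m=0$. Hence $A(r,r)$ is an absolutely convergent series in the exponentials $e^{i\rho_{j'}m\cdot r}$. Its constant term is the average of $\hat A(q)^{\sigma\sigma}_{o_j,o_j}$ over $\Gamma_j^*$. The other exponentials have mean zero over the sublattice, by incommensurability. Since $|\Gamma||\Gamma^*|=(2\pi)^2$, this proves the trace formulas for polynomials. The general case follows by uniform approximation.
\end{proof}

Define the density of states measure $dN$ and the current correlation measure $\mathsf m$ by
\[
\int f\,dN=\cT(f(H)),\qquad \int f_1(E)f_2(E')\,d\mathsf m(E,E')=\cT(f_1(H)Jf_2(H)J).
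\]
Both measures are positive. Let $N(E)$ be the $dN$-measure of $(-\infty,E)$. The total mass of $dN$ is $4/|\Gamma|$, so neutrality means $N(E)=2/|\Gamma|$. Let $f_T$ be the Fermi function at temperature $T>0$. The Kubo conductivity at a frequency $\Omega$ with $\Im\Omega>0$ is
\begin{equation}\label{eq:kubo}
\varsigma_T(\Omega):=\int\frac{f_T(E)-f_T(E')}{E'-E}\,\frac{i}{\Omega+E-E'}\,d\mathsf m(E,E'),
\end{equation}
where the first factor is read as $-f_T'(E)$ on the diagonal.

\section{Effective continuum model and main theorems}\label{sec:eff}
\subsection{The BM model}
Assign to the sites the momenta $p_{(1,m)}:=m^\perp$ and $p_{(2,m)}:=-(K+m)^\perp$. The set $\cK:=\{-p_x:x\in X\}$ is a honeycomb lattice with bond length $|K|$. For fixed $\alpha$, the entries of $\eps^{-1}(\hH(K_1+\eps k)-E_0)$ converge as $\eps\to0$ to those of
\[
B(k)_{xx}:=L(k+p_x),\qquad B(k)_{(1,m),(2,m')}=B(k)_{(2,m'),(1,m)}:=\alpha\,\mathfrak t(m+m'),
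\]
where $\mathfrak t(m):=|\Gamma|^{-1}u_m\hat g(K+m)u_m^\dagger$. For real $k$, the operator $B(k)$ is self-adjoint with compact resolvent. It is the Bloch fiber of the BM Hamiltonian
\[
\begin{pmatrix}L(-i\nabla)&\alpha\mathfrak T(r)\\ \alpha\mathfrak T(r)^\dagger&L(-i\nabla)\end{pmatrix},\qquad \mathfrak T(r):=\sum_{m\in\cR^*}\mathfrak t(m)e^{i(K+m)^\perp\cdot r}.
\]
The three terms with $|K+m|=|K|$ form the potential of \cite{BM}.

\begin{definition}\label{def:sm}
A number $\alpha\in\R$ is \emph{semimetallic} if $\dim\ker B(0)=2$ and there is $c>0$ such that
\begin{equation}\label{eq:sm}
\norm{B(k)u}\ge c\dist(k,\cK)\norm u\qquad\text{for all }k\in\R^2\text{ and all }u\text{ in the domain}.
\end{equation}
\end{definition}

In this case, the compression of $L(k)$ to $\ker B(0)$ has eigenvalues $\pm v_0|k|$ with $v_0>0$; see Lemma \ref{lem:BM}. We call $v_0$ the BM velocity.

\begin{proposition}\label{prop:sm}
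Let $g$ satisfy Assumption \ref{ass:g}.
\begin{enumerate}
\item If $|\alpha|\sup_r\norm{\mathfrak T(r)}<|K|/3$, then $\alpha$ is semimetallic.
\item If $g_0=0$, then every $\alpha\in\R$ is either semimetallic or \emph{magic}, meaning that $\ker B(k)\ne\{0\}$ for all $k$. The magic values form a discrete set.
\item The semimetallic property persists under changes of $\alpha$ and $g$ for which the change in $\alpha\mathfrak T$ is sufficiently small in the supremum norm.
\end{enumerate}
\end{proposition}

Part 2 is known \cite{BEWZ,Zw}. We prove all three parts in Appendix \ref{app:ex}.

\subsection{Main theorems}
\begin{theorem}\label{thm:dirac}
Let Assumptions \ref{ass:h} and \ref{ass:g} hold, and let $\alpha_0$ be semimetallic with BM velocity $v_0$. There is $\eta_0>0$ with the following property. Suppose that $\theta$ is non-resonant, $\lambda=\alpha\eps$, and
\[
\eta:=\eps+|\alpha-\alpha_0|\le\eta_0 .
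\]
Then there are $E_D\in\R$ and $v>0$ such that the following hold.
\begin{enumerate}
\item $E_D$ is an eigenvalue of $\hH(K_1)$ of multiplicity exactly two, and its eigenvectors decay exponentially in $|m|$.
\item There is an isometry $\Phi$ from $\C^2$ onto this eigenspace such that, for all $k\in\R^2$ and $\zeta\in\C\setminus\R$,
\[
\delta\big(\hH(K_1+\delta k)-E_D-\delta\zeta\big)^{-1}\longrightarrow\Phi\,(vL(k)-\zeta)^{-1}\Phi^\dagger\qquad\text{strongly as }\delta\downarrow0 .
\]
\item As $\eta\to0$, we have $v\to v_0$ and $(E_D-E_0)/\eps\to0$.
\end{enumerate}
\end{theorem}

By Proposition \ref{prop:sym} below, there are Dirac points with the same $E_D$ and $v$ at $-K_1$ and $\pm K_2$. By Lemma \ref{lem:fiber}, the eigenvectors give bounded quasi-periodic solutions of $H\psi=E_D\psi$. The next theorem shows that these four cones account for all low-energy states, to leading order.

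\begin{theorem}\label{thm:ids}
Under the hypotheses of Theorem \ref{thm:dirac},
\[
N(E_D+E)=\frac2{|\Gamma|}+\frac{E|E|}{\pi v^2}+O(|E|^{5/2})\qquad\text{as }E\to0 .
\]
\end{theorem}

\begin{theorem}\label{thm:cond}
Under the hypotheses of Theorem \ref{thm:dirac}, let the Fermi energy be $E_D$. Then the limit $\varsigma_0(\Omega):=\lim_{T\downarrow0}\varsigma_T(\Omega)$ exists for $\Im\Omega>0$. For every $c>0$,
\[
\varsigma_0(\Omega)\to\frac14\qquad\text{as }\Omega\to0\text{ with }\Im\Omega\ge c|\Omega| .
\]
\end{theorem}

\begin{remark}
The threshold on $\theta$ is uniform on compact sets of semimetallic $\alpha$. For chiral tunneling, bounded $\alpha$ and non-resonant $\theta\to0$, a metallic or insulating phase at neutrality is therefore confined to $\lambda/\theta$ within $o(1)$ of a magic value. The semimetal reappears after every magic angle, which agrees with the re-entrant phases seen numerically in related models \cite{Fu}.
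\end{remark}

\section{Symmetries}\label{sec:sym}
\subsection{Tight-binding model}
For $m\in\cR^*$, let $T_{\rho_jm}$ multiply by $u_m$ at every site, and move each site $(j',m')$ to $(j',m'+m)$. These unitaries commute, and they generate a representation $G\mapsto T_G$ of $\cR_1^*\oplus\cR_2^*$.

Let $O$ belong to the dihedral group $D_6$ of symmetries of $\cR$. Let $U_O$ move $(j,m)$ to $(j,Om)$ if $O$ is a rotation, and to $(j',Om)$ if $O$ is a reflection. In addition, let it exchange the sublattices if $O\tau^A\in\tau^B+\cR$. Then $U_OT_G=T_{OG}U_O$. We call the operators $T_GU_O$ \emph{symmetries}. Finally, let $\cC$ act at each site by $u\mapsto\sigma_1\bar u$. It commutes with all symmetries.

For complex $q$, define the position $\xi_x$ of a site and its distance $d_x$ to resonance by
\[
\xi_{(1,m)}:=\Re q+\rho_2m,\qquad \xi_{(2,m)}:=-\rho_1m,\qquad d_{(j,m)}:=\dist\big(\Re q+\rho_{j'}m,\ \pm K_j+\cR_j^*\big).
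\]
We write $|x-y|:=|\xi_x-\xi_y|$. The interlayer blocks of $\hH(q)$ are then $O(|\lambda|e^{-\kappa|x-y|})$.

\begin{proposition}\label{prop:sym}
We have
\[
\hH(q)\,T_GU_O=T_GU_O\,\hH(O^{-1}(q+G)),\qquad \cC\hH(q)=\hH(\bar q)\,\cC .
\]
The induced map from the sites at $O^{-1}(q+G)$ to the sites at $q$ preserves $d_x$ and $|x-y|$.
\end{proposition}
\begin{proof}
We substitute into \eqref{eq:fiber}. For $T_G$, use \eqref{eq:um} and $(\rho_2-\rho_1)m=\eps m^\perp$. For $U_O$, use that $h$ and $g$ are radial, and that a reflection satisfies $O\rho_j=\rho_{j'}O$ and $(Om)^\perp=-O(m^\perp)$. For $\cC$, use that $h$ and $\hat g$ are real on $\R^2$ and that $\tau^B=-\tau^A$. In each case the positions change by a rigid motion.
\end{proof}

Set $\cU:=T_{\rot_{2\pi/3}K_1-K_1}U_{\rot_{2\pi/3}}$. This operator multiplies by $\Lambda$ and rotates the labels $p_x$ by $2\pi/3$. It satisfies
\begin{equation}\label{eq:rot}
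\hH(K_1+\rot_{2\pi/3}k)\,\cU=\cU\,\hH(K_1+k).
\end{equation}
Suppose that $d_x\le\eps$ at $q$. There is a unique symmetry $\cS_x=T_GU_O$ with $O\in\{\pm I,\pm\mathfrak m\}$ that moves $o$ to $x$, and for which $k_x:=O^{-1}(q+G)-K_1$ satisfies $|\Re k_x|=d_x$. The four choices of $O$ correspond to the four Dirac points. We have
\begin{equation}\label{eq:Sx}
\hH(q)\,\cS_x=\cS_x\,\hH(K_1+k_x).
\end{equation}
If we allow all $O\in D_6$, then $\cS_x$ is unique up to multiplication on the right by a power of $\cU$. Indeed, the powers of $\cU$ are the only symmetries that fix both $o$ and $K_1$.

The following lemma is the first-order part of the argument in \cite[Theorem 2.1]{QKLW}.

\begin{lemma}\label{lem:form}
Let $f(k,z)$ be a holomorphic $2\times2$ matrix function near $(0,E)$, where $E\in\R$. Suppose that for real $(k,z)$,
\[
f(\rot_{2\pi/3}k,z)=\Lambda f(k,z)\Lambda^\dagger,\qquad f(k,z)=f(k,z)^\dagger=\sigma_1\overline{f(k,z)}\sigma_1 .
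\]
Then the first-order Taylor polynomial of $f$ at $(0,E)$ is $a+Z(E-z)+L_w(k)$, for some $a,Z\in\R$ and $w\in\C$.
\end{lemma}
\begin{proof}
The matrix $f(0,z)$ commutes with $\Lambda$, so it is diagonal. By the second condition, it is a real scalar. In the term linear in $k$, the diagonal entries are rotation invariant and hence vanish. The upper right entry is multiplied by $\bar\omega$ under the rotation, so it is a multiple of $k_1-ik_2$.
\end{proof}

\subsection{Continuum model}
Let $\cP$ move $(j,m)$ to $(j,\mathfrak mm)$ and multiply by $(-1)^j\sigma_1$. It reflects each $p_x$ to $-\mathfrak mp_x$. This is the particle-hole symmetry of \cite[Section 4.3]{QKLW}.

\begin{proposition}\label{prop:symB}
For all real $\alpha$ and $k$, the following hold.
\begin{enumerate}
\item For $x=(1,m)$, set $\cS=T_{\eps m^\perp}$ and $O=I$. For $x=(2,m)$, set $\cS=T_{-\eps m^\perp}U_{\mathfrak m}$ and $O=\mathfrak m$. Then $B(k)\cS=\cS B(O(k+p_x))$.
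\item $B(\rot_{2\pi/3}k)\,\cU=\cU B(k)$, $\ \cC B(k)=B(k)\cC$, and $\cP B(k)=-B(-\mathfrak mk)\cP$.
\item $\ker B(0)$ contains eigenvectors of $\cU$ with eigenvalues $\omega$ and $\bar\omega$.
\end{enumerate}
\end{proposition}
\begin{proof}
The matrices of $\cS$, $\cU$ and $\cC$ do not depend on $\theta$, so their identities follow from Proposition \ref{prop:sym} by letting $\eps\to0$. The identity for $\cP$ follows from $\sigma_1L(p)\sigma_1=-L(-\mathfrak mp)$ and $\sigma_1\mathfrak t(m)\sigma_1=\mathfrak t(\mathfrak mm)$.

Part 3 is the protected-state argument of \cite{TKV,BEWZ}; see also \cite{BQTWY}. Since $\cP\cU=\cU^{-1}\cP$, the antiunitary $\cC\cP$ preserves $\ker(\cU-\omega)$. It anticommutes with $B(0)$, so the spectrum of $B(0)$ on this space is symmetric about zero. The kernel there is one-dimensional at $\alpha=0$, and so it has odd dimension for every $\alpha$. Applying $\cC$ gives the eigenvalue $\bar\omega$.
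\end{proof}

\section{Conclusion}\label{sec:conc}
At small non-resonant angles, Umklapp scattering does not destroy a Dirac semimetal predicted by the BM model, and it leaves the low-frequency conductivity unchanged. Several questions remain open. We have not computed $\eta_0$, so the theorems do not cover a specified angle such as $1.1^\circ$. For equal $AA$ and $AB$ tunneling, we verify Definition \ref{def:sm} only in the interval of Proposition \ref{prop:sm}; for larger $\alpha$ it remains a hypothesis on a periodic operator. We also prove nothing at resonant angles or at the magic values of $\alpha$, and the model includes neither in-plane relaxation nor interactions.

\appendix
\section{Proofs of main results}\label{app:proofs}
Throughout this appendix, $B(k)$ is taken at $\alpha_0$. Until the end of Section \ref{sub:iter}, the constants $C,c$ depend only on $h$, $g$ and $\alpha_0$, unless a subscript indicates otherwise.

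\subsection{Preliminary lemmas}
For a block matrix indexed by sites, set
\[
\norm A_\gamma:=\max\Big\{\sup_x\sum_ye^{\gamma|x-y|}\norm{A_{xy}},\ \sup_y\sum_xe^{\gamma|x-y|}\norm{A_{xy}}\Big\}.
\]
For $\gamma\ge0$, this norm is submultiplicative and dominates the operator norm.

We recall the algebra of Schur complements. Let $\Pi=1-Q$ be an orthogonal projection, and suppose that $QAQ$ is invertible on $\Ran Q$. Set
\[
\cG:=Q(QAQ)^{-1}Q,\qquad \Psi:=(1-\cG A)\Pi,\qquad F:=\Pi A\Psi .
\]
We call $F$ the Schur complement and $\Psi$ the lifting. Then $A\Psi=F$, $\Pi\Psi=\Pi$, and
\begin{equation}\label{eq:schur}
u=\Psi\Pi u+\cG Au,\qquad \Pi Au=F\Pi u+\Pi A\cG Au .
\end{equation}
Schur complements and liftings may be computed in stages. If $A$ is self-adjoint and depends on a real parameter, with $\Pi$ fixed, then
\begin{equation}\label{eq:FH}
\partial F=\Psi^\dagger(\partial A)\Psi,\qquad A=(1+\cG A\Pi)^\dagger(F+QAQ)(1+\cG A\Pi).
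\end{equation}
Writing $\cG(z),\Psi(z),F(z)$ for the objects associated with $A-z$, we also have
\begin{equation}\label{eq:res}
(A-z)^{-1}=\cG(z)+\Psi(z)F(z)^{-1}\Psi(\bar z)^\dagger,\qquad \Psi(z)-\Psi(0)=z\,\cG(z)\Psi(0).
\end{equation}

We need three lemmas. The first separates the resonant sites, the second is the residual estimate for the continuum model, and the third reduces that model to a $2\times2$ matrix.

\begin{lemma}\label{lem:sep}
If $x\ne y$ and $d_x,d_y\le\delta\le\eps$, then $|x-y|\ge\ell(\delta):=\max\{1/(2\eps),\ \log^2\delta\}$.
\end{lemma}
\begin{proof}
Suppose first that $x$ and $y$ lie in the same layer $j$. Then $\xi_x-\xi_y$ is a nonzero point of $\cR_{j'}^*\subset|K|\rho_{j'}\cR$, and it is within $2\delta$ of $|K|\rho_j\cR$. Suppose next that $x=(1,m)$ and $y=(2,m')$. Then $\xi_x-\xi_y=\Re q+\rho_2m+\rho_1m'$ is within $\delta$ of both $\pm K_1+\cR_1^*$ and $\pm K_2+\cR_2^*$, and neither set contains $0$.

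In both cases, after a reflection if necessary, we obtain $R\in\cR\setminus\{0\}$ with
\[
\dist(\rot_\theta R,\cR)\le2\delta/|K|<\delta,\qquad |x-y|\ge|K||R|-\delta\ge|R| .
\]
If $|R|\le1/(2\eps)$, then the distance on the left is $\eps|R|\ge\delta$, which is impossible. Hence $|R|>1/(2\eps)$, and \eqref{eq:NR} gives $|R|\ge\log^2\delta$.
\end{proof}

\begin{lemma}\label{lem:resid}
Fix $M>0$. For $k\in\C^2$ with $|k|\le M$ and for small $\eta$,
\[
\norm{(\hH(K_1+\eps k)-E_0-\eps B(k))u}\le C_M\,\eps\eta\,\norm{\langle p_x\rangle^2u}.
\]
\end{lemma}
\begin{proof}
The diagonal block at a site $x$ of layer $j$ is $\tilde h_j(K_j+\eps(k+p_x))$. The second derivatives of $\tilde h$ are bounded and $\rho_j=I+O(\eps)$, so this block equals $E_0+\eps L(k+p_x)+O(\eps^2\langle p_x\rangle^2)$.

Both interlayer parts are $\eps$ times bounded operators. Replacing $\alpha$ by $\alpha_0$ therefore costs $O(\eps\eta)\norm u$, and the estimate is immediate for the part of $u$ supported where $|p_y|>1/\eps$. Suppose that $|p_y|\le1/\eps$. In the $(x,y)$ blocks, the two arguments of $\hat g$ differ by at most $C_M\eps(\langle p_y\rangle+|p_x-p_y|)$, and the argument in $B$ has modulus $|p_x-p_y|$. By Cauchy's estimate for $\nabla\hat g$, the blocks differ by at most $C_M\eps^2\langle p_y\rangle e^{-c|p_x-p_y|}$. Schur's test completes the proof.
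\end{proof}

By Proposition \ref{prop:symB}, $\ker B(0)$ has an orthonormal basis $\varphi^0=(\varphi^0_A,\cC\varphi^0_A)$ with $\cU\varphi^0=\varphi^0\Lambda$. We regard $\varphi^0$ as a map from $\C^2$. Fix $M_0$ such that $s_0:=\norm{1_{|p_x|\le M_0}\varphi_A^0}>0$, and set
\[
\varphi:=s_0^{-1}1_{|p_x|\le M_0}\varphi^0,\qquad \Pi_o:=\varphi\varphi^\dagger,\qquad Q_o:=1-\Pi_o .
\]
The cutoff commutes with $\cU$ and $\cC$. Hence $\cU\varphi=\varphi\Lambda$, the operator $\cC$ exchanges the columns of $\varphi$, and we have $\varphi^\dagger\varphi=I$ and $\varphi^\dagger\varphi^0=s_0I$.

\begin{lemma}\label{lem:BM}
For $(k,\zeta)$ in a complex neighborhood of $0$, the operator $Q_o(B(k)-\zeta)Q_o$ has a uniformly bounded inverse on $\Ran Q_o$. In the basis $\varphi$, the Schur complement is
\[
f_B(k,\zeta)=-Z_0\zeta+L_{w_0}(k)+O(|k|^2+|\zeta|^2),\qquad Z_0=s_0^{-2}\ge1,\quad |w_0|=Z_0v_0>0 .
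\]
The lifting $\psi_B:=\Psi\varphi$ satisfies $\norm{\langle p_x\rangle^2\psi_B}\le C$.
\end{lemma}
\begin{proof}
Suppose that $\Pi_ou=0$ and $B(0)u=\varphi a$. Applying $\varphi^{0\dagger}$ gives $a=0$, so $u\in\ker B(0)$. Then $\varphi^\dagger u=0$ forces $u=0$. Thus $Q_oB(0)Q_o$ is injective. It is self-adjoint with compact resolvent, so it is invertible, and so are its small perturbations.

At $(0,0)$ we have $\psi_B=\varphi^0/s_0$ and $f_B=0$. The expansion now follows from Lemma \ref{lem:form} and \eqref{eq:FH}. If $w_0$ were zero, then $B(k)\psi_B(k,0)=\varphi f_B(k,0)$ would be $O(|k|^2)$, contradicting \eqref{eq:sm}.

Finally, $(B(k)-\zeta)\psi_B$ has finite support, and the interlayer part of $B$ is bounded on $\ell^2$ with any polynomial weight. The equation therefore bounds first $\langle p_x\rangle\psi_B$ and then $\langle p_x\rangle^2\psi_B$.
\end{proof}

\subsection{Reduction on all scales}\label{sub:iter}
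We use four small constants, chosen in the order $b,\vartheta,\mu,\beta$. The threshold $\eta_0$ is chosen last. The scales and the permitted errors are
\[
\delta_n:=\beta\eps\,\vartheta^n,\qquad e_n:=\mu\,\vartheta^{n/2}\delta_n,\qquad n\ge0 .
\]
A pair $(q,S)$ with $q\in\C^2$ and $S\subset X$ is called \emph{$n$-admissible} if
\[
|\Im q|\le b\delta_n,\qquad \{x:d_x\le\delta_n/2\}\subset S\subset\{x:d_x\le2\delta_n\}.
\]
For $x\in S$, set $\varphi_x:=\cS_x\varphi$. It is supported within a bounded distance of $x$, on sites with $d\le C\eps$. By Lemma \ref{lem:sep}, these supports are disjoint when $\eps$ is small. Hence
\[
\Pi=\Pi_S:=\sum_{x\in S}\varphi_x\varphi_x^\dagger
\]
is an orthogonal projection. Let $F^S(q,z)$ be the Schur complement of $\hH(q)-z$ on $\Ran\Pi_S$. We write its blocks as $F^S_{xy}:=\varphi_x^\dagger F^S\varphi_y$, and its off-diagonal part as $F^S_{\rm off}$.

The space $\Ran\varphi$ is invariant under $\cU$, so $\Ran\varphi_x$ is unaffected by the ambiguity in $\cS_x$ noted after \eqref{eq:Sx}. It follows that $\Pi_S$ and $F^S$ transform covariantly under all symmetries and under $\cC$.

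\begin{proposition}\label{prop:main}
The constants can be chosen, with $\mu$ as small as we wish, so that the following holds for $\eta\le\eta_0$. Let $E_0$ be as in Assumption \ref{ass:h}, and let $Z_0,w_0$ be as in Lemma \ref{lem:BM}. There are sequences $E_n,Z_n\in\R$ and $w_n\in\C$ starting from these values, and a decreasing sequence $\kappa_n\ge\kappa_0/2>0$, with
\begin{equation}\label{eq:flow}
|E_{n+1}-E_n|\le2e_n,\qquad \max\{|Z_{n+1}-Z_n|,\ |w_{n+1}-w_n|\}\le\frac{e_n}{b\delta_n}.
\end{equation}
For every $n$-admissible $(q,S)$ and every $z$ with $|z-E_n|\le b\delta_n$, the Schur complement $F^S(q,z)$ exists and satisfies
\begin{equation}\label{eq:Hn}
\sup_{x\in S}\norm{F^S_{xx}-Z_n(E_n-z)-L_{w_n}(k_x)}\le e_n,\qquad \norm{F^S_{\rm off}}_{\kappa_n}\le\vartheta^2e_n .
\end{equation}
\end{proposition}

The case $n=0$ rests on the following gap estimate. This is where the global condition \eqref{eq:sm} enters.

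\begin{lemma}\label{lem:gap}
There is $c_1>0$ such that, for every small $\beta$ and all $\eta$ small enough in terms of $\beta$, the following holds. If $q$ is real and $(q,S)$ is $0$-admissible, then the operator
\[
A:=Q(\hH(q)-E_0)Q+\eps\Pi
\]
satisfies $\norm{Au}\ge c_1\delta_0\norm u$ for all $u$.
\end{lemma}
\begin{proof}
Let $H_0$ be the site-diagonal part of $\hH(q)$. Since $H_0-E_0=O(\eps)$ on the supports of the $\varphi_x$, we can write
\begin{equation}\label{eq:Y}
A=H_0-E_0+\eps Y,\qquad \norm Y_{\kappa/2}\le C .
\end{equation}
We first consider $u$ supported in a set of diameter at most $\varrho$, where $\varrho$ is fixed.

By \eqref{eq:mono} and \eqref{eq:Y}, there is a constant $M$ such that $\norm{Au}\ge\eps\norm u$ if $d_x>M\eps$ throughout the support of $u$. Otherwise, after applying a symmetry, we may assume that $o$ lies in the support and that $q=K_1+\eps k$ with $|k|\le M$. Sites within distance $1/\eps$ of $o$ then satisfy $d_x=\eps|k+p_x|$. At most one of these sites, say $y$, belongs to $S$, and it satisfies $|p_y|\le M+1$. The other sites of $S$ contribute $O(\eps e^{-c/\eps})\norm u$ to $Au$.

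If there is no such $y$, then $\dist(k,\cK)\ge\beta/2$. Lemma \ref{lem:resid} gives $Au=\eps B(k)u+o(\eps)\norm u$ as $\eta\to0$, and we apply \eqref{eq:sm}. If there is such a $y$, we move it to $o$ by a symmetry, so that $|k|\le2\beta$. Then
\[
Au=\eps\big(Q_oB(k)Q_o+\Pi_o\big)u+o(\eps)\norm u,
\]
and we apply Lemma \ref{lem:BM}. In all cases, $\norm{Au}\ge2c_1\beta\eps\norm u$ once $\eta$ is small in terms of $\beta$ and $\varrho$. The constant $c_1$ depends on neither of them.

For general $u$, choose $\chi\in C_c^\infty(\R^2;\R)$ supported in the unit disc, with $\sum_{a\in\mathbb Z^2}\chi(\cdot-a)^2=1$. Set $\chi_a(x):=\chi(2\xi_x/\varrho-a)$. Then $\sum_a|\chi_a(x)-\chi_a(y)|^2\le C|x-y|^2/\varrho^2$. By \eqref{eq:Y} and Schur's test, $\sum_a\norm{[A,\chi_a]u}^2\le C\eps^2\varrho^{-2}\norm u^2$. Therefore
\[
\norm{Au}\ge\Big(\sum_a\norm{A\chi_au}^2\Big)^{1/2}-\frac{C\eps}\varrho\norm u\ge\Big(2c_1\beta-\frac C\varrho\Big)\eps\norm u .
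\]
It remains to choose $\varrho$ large in terms of $\beta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
We require
\[
b\le\min\{1/4,\ v_0/64\},\qquad 19\sqrt\vartheta\le b^2,
\]
and we take $b$ small compared with $c_1$. We take $\mu$ small in terms of $b,\vartheta,Z_0$ and $w_0$. Then \eqref{eq:flow} keeps $Z_n$ in $[Z_0/2,2Z_0]$ and $|w_n|$ in $[|w_0|/2,2|w_0|]$.

\medskip
\textbf{I. The moir\'e scale.} Let $(q,S)$ be $0$-admissible and $|z-E_0|\le b\delta_0$. The operator $A:=Q(\hH(q)-z)Q+\eps\Pi$ differs by at most $Cb\delta_0\le c_1\delta_0/2$ from the operator of Lemma \ref{lem:gap} at $\Re q$. Hence $\norm{A^{-1}}\le2/(c_1\delta_0)$, and $F^S$ exists.

We apply the Combes--Thomas argument. As in \eqref{eq:Y}, $A$ is a site-diagonal operator plus $\eps Y$, with $\norm Y_{\kappa/2}\le C$. For bounded $1$-Lipschitz functions $\phi$ on the sites and for $\gamma\le\kappa/4$, it follows that $\norm{e^{\gamma\phi}Ae^{-\gamma\phi}-A}\le C\gamma\eps$. Choosing $\gamma$ small in terms of $\beta$ gives $\norm{(A^{-1})_{xy}}\le C\delta_0^{-1}e^{-\gamma|x-y|}$. Since $(\hH-z)\Pi$ and $\Pi(\hH-z)$ are $O(\eps)$ in $\norm\cdot_{\kappa/2}$, we obtain
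\begin{equation}\label{eq:first}
\norm{\cG}\le C_\beta/\eps,\qquad \norm\Psi_{\gamma/2}\le C_\beta,\qquad \norm{F^S}_{\gamma/2}\le C_\beta\eps .
\end{equation}
Set $\kappa_0:=\gamma/4$. By Lemma \ref{lem:sep}, $\norm{F^S_{\rm off}}_{\kappa_0}\le C_\beta\eps e^{-\gamma/(8\eps)}$. This is at most $\vartheta^2e_0$ when $\eps$ is small.

For a diagonal block, we may assume by symmetry that $x=o$, $q=K_1+\eps k$ and $z=E_0+\eps\zeta$, with $|k|,|\zeta|\le3\beta$. Take $\psi_B=\psi_B(k,\zeta)$ from Lemma \ref{lem:BM}. Its weighted bound and Lemma \ref{lem:sep} give $\Pi\psi_B=\varphi+O(\eps^2)$. Hence $\psi:=\varphi+Q\psi_B$ equals $\psi_B+O(\eps^2)$, and Lemma \ref{lem:resid} gives
\[
(\hH-z)\psi=\eps\varphi f_B(k,\zeta)+O(\eps\eta),\qquad \Pi\psi=\varphi .
\]
Now use the second identity in \eqref{eq:schur}, together with $\cG\varphi=0$ and \eqref{eq:first}. We find
\[
F^S_{oo}=\eps f_B(k,\zeta)+O_\beta(\eps\eta)=Z_0(E_0-z)+L_{w_0}(\eps k)+O(\eps\beta^2)+O_\beta(\eps\eta).
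\]
The error is at most $e_0=\mu\beta\eps$ if we take $\beta$ small and then $\eta$ small. This proves \eqref{eq:Hn} for $n=0$.

\medskip
\textbf{II. The new cone.} Assume that \eqref{eq:Hn} holds at step $n$. Let $S^\circ$ be the set $\{x:d_x\le\delta_n\}$ at $q=K_1$. The pair $(K_1+k,S^\circ)$ is $n$-admissible for all complex $k$ with $|k|\le b\delta_n$, and $\Pi_{S^\circ}$ does not depend on $k$. Hence
\[
f(k,z):=F^{S^\circ}(K_1+k,z)_{oo}
\]
is holomorphic for $|k|,|z-E_n|\le b\delta_n$. It differs there from $Z_n(E_n-z)+L_{w_n}(k)$ by at most $e_n$.

The set $S^\circ$ is invariant under $\cU$, so $f$ satisfies the hypotheses of Lemma \ref{lem:form}. Write its first-order Taylor polynomial at $(0,E_n)$ as $a+Z_{n+1}(E_n-z)+L_{w_{n+1}}(k)$, and set $E_{n+1}:=E_n+a/Z_{n+1}$. We have $|a|\le e_n$, and Cauchy's estimates give \eqref{eq:flow}. Applied along complex lines through $(0,E_n)$, they also bound the Taylor remainder:
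\begin{equation}\label{eq:taylor}
\norm{f(k,z)-Z_{n+1}(E_{n+1}-z)-L_{w_{n+1}}(k)}\le2\Big(\frac{3\vartheta}b\Big)^2e_n\qquad\text{for }|k|,|z-E_n|\le3\delta_{n+1}.
\end{equation}

\medskip
\textbf{III. Elimination of one shell.} Let $(q,S')$ be $(n+1)$-admissible, and let $|z-E_{n+1}|\le b\delta_{n+1}$. Since $e_n\le(\mu/\vartheta)\delta_{n+1}$, we have $|z-E_n|\le3\delta_{n+1}\le b\delta_n$. Let $S$ be any set for which $(q,S)$ is $n$-admissible. Then $S'\subset S$.

For $x\in S\setminus S'$, we have $|\Re k_x|\ge\delta_{n+1}/2$ and $|\Im k_x|\le b\delta_{n+1}$. By \eqref{eq:Hn}, the smallest singular value of $F^S_{xx}$ is at least
\[
\tfrac12|w_0|\big(\tfrac12-b\big)\delta_{n+1}-2Z_0(b\delta_{n+1}+2e_n)-e_n\ge\tfrac1{16}|w_0|\delta_{n+1}.
\]
A Neumann series now inverts the restriction of $F^S$ to $S\setminus S'$, with
\begin{equation}\label{eq:shell}
\norm{(F^S|_{S\setminus S'})^{-1}}_{\kappa_n}\le\frac{32}{|w_0|\delta_{n+1}} .
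\end{equation}
Thus $F^{S'}$ exists, and it is the Schur complement of $F^S$ onto $S'$. The blocks between $S'$ and $S\setminus S'$ are off-diagonal, so
\begin{equation}\label{eq:corr}
\norm{F^{S'}-F^S|_{S'}}_{\kappa_n}\le\frac{32(\vartheta^2e_n)^2}{|w_0|\delta_{n+1}}\le\vartheta^2e_n .
\end{equation}

It follows that $\norm{F^{S'}_{\rm off}}_{\kappa_n}\le2\vartheta^2e_n$. Define
\[
\kappa_{n+1}:=\kappa_n-\frac{\log(2\vartheta^{-3/2})}{\ell(2\delta_{n+1})}.
\]
By Lemma \ref{lem:sep}, $\norm{F^{S'}_{\rm off}}_{\kappa_{n+1}}\le\vartheta^{3/2}\vartheta^2e_n=\vartheta^2e_{n+1}$. Since $\ell(2\delta_n)\ge\max\{1/(2\eps),n^2\}$, the total decrease of $\kappa_n$ is at most $C_\vartheta\sqrt\eps$. This is less than $\kappa_0/2$ when $\eps$ is small.

To estimate a diagonal block, we use the fact that $F^{S'}$ does not depend on the choice of $S$. Given $x\in S'$, let $S$ be the image of $S^\circ$ under $\cS_x$. Since $|k_x|\le3\delta_{n+1}$, the pair $(K_1+k_x,S^\circ)$ is $n$-admissible, and hence so is $(q,S)$. By \eqref{eq:Sx}, we have $F^S_{xx}=f(k_x,z)$ exactly. Combining \eqref{eq:taylor} and \eqref{eq:corr} gives
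\[
\norm{F^{S'}_{xx}-Z_{n+1}(E_{n+1}-z)-L_{w_{n+1}}(k_x)}\le19\vartheta^2b^{-2}e_n\le\vartheta^{3/2}e_n=e_{n+1}.
\]
This closes the induction.
\end{proof}

\subsection{Theorem \ref{thm:dirac}}
We now fix $\theta$ and $\lambda$, and allow all constants to depend on them. By \eqref{eq:flow}, $(E_n,Z_n,w_n)$ converges to a limit $(E_D,Z,w)$. We set $v:=|w|/Z$. Then $|E_D-E_n|\le4e_n$ and $v\ge v_0/4$.

For real $q$, let $S_n:=\{x:d_x\le\delta_n\}$. Denote the objects associated with $S_n$ and $\hH(q)-E_D-z$ by $\Pi_n,Q_n,\cG_n(z),\Psi_n(z),F_n(z)$. We omit the argument when $z=0$. Define
\[
D_n:=Z^{-1}\sum_{x\in S_n}\varphi_xL_w(k_x)\varphi_x^\dagger,\qquad W_n:=Z^{-1/2}\Psi_n .
\]
We regard $D_n$ and functions of it as operators on $\Ran\Pi_n$, extended by zero. For $|z|\le b\delta_n/2$, Proposition \ref{prop:main} gives, uniformly in $q$,
\begin{equation}\label{eq:limit}
F_n(z)=Z(D_n-z\Pi_n)+O(\delta_n^{3/2}).
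\end{equation}
This estimate persists when $q$ moves by a complex vector of length at most $b\delta_n$, with $S_n$ fixed. By Cauchy's estimates and \eqref{eq:FH}, it follows that
\begin{equation}\label{eq:W}
W_n^\dagger W_n=\Pi_n+O(\delta_n^{1/2}),\qquad W_n^\dagger(\partial_{q_i}\hH)W_n=\partial_{q_i}D_n+O(\delta_n^{1/2}).
\end{equation}
Here $\partial_{q_i}$ acts only on the $k_x$. Moreover, the self-adjoint operator $Q_n(\hH-E_D)Q_n$ has no spectrum in $[-b\delta_n/2,b\delta_n/2]$ on $\Ran Q_n$. Hence
\begin{equation}\label{eq:G}
\norm{\cG_n(z)}\le C/\delta_n\qquad\text{for }|z|\le b\delta_n/4 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:dirac}]
Take $q=K_1$. We have $\Psi_{n+1}=\Psi_n\Theta_n$, where $\Theta_n$ is the lifting for $F_n$ from $S_{n+1}$ to $S_n$. By \eqref{eq:Hn} and \eqref{eq:shell}, $\Theta_n$ differs from the inclusion by $O(\vartheta^{n/2})$ in $\norm\cdot_{\kappa_0/2}$. Together with \eqref{eq:first}, this shows that the $\Psi_n$ are bounded in that norm. It also shows that $\Psi_n\varphi$ converges, in $\ell^1$ with weight $e^{\kappa_0|x-o|/2}$, to a limit $\psi$. Since $(\hH-E_D)\Psi_n\varphi=F_n\varphi\to0$, we have $(\hH(K_1)-E_D)\psi=0$.

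Conversely, let $u$ be an eigenvector with eigenvalue $E_D$. By \eqref{eq:schur}, $u=\Psi_n\Pi_nu$. By Lemma \ref{lem:sep}, $\Pi_nu\to\Pi_ou$. Hence $u=\psi\varphi^\dagger u$.

By \eqref{eq:W}, $\psi^\dagger\psi=ZI$ and $\psi^\dagger(k\cdot\nabla\hH)\psi=L_w(k)$. This proves part 1. Changing the phases of the columns of $Z^{-1/2}\psi$ gives an isometry $\Phi$ with $\Phi^\dagger(k\cdot\nabla\hH)\Phi=vL(k)$.

For part 2, let $R_\delta$ be the rescaled resolvent in the statement, so that $\norm{R_\delta}\le1/|\Im\zeta|$. Set $A:=\hH(K_1)-E_D$. Then
\[
R_\delta\big(\delta^{-1}A+k\cdot\nabla\hH-\zeta\big)=1+O(\delta).
\]
Thus $R_\delta A\to0$, and so $R_\delta\to0$ strongly on $(\ker A)^\perp$. Applying the same identity to $\Phi$ gives $R_\delta\Phi(vL(k)-\zeta)\to\Phi$. This proves part 2.

Finally, \eqref{eq:flow} gives $|E_D-E_0|\le4\mu\beta\eps$ and $|v-v_0|\le C\mu$, with $C$ depending only on $h,g,\alpha_0$. We may take $\mu$ arbitrarily small if $\eta$ is small enough. The numbers $E_D$ and $v$ do not depend on this choice, since they are determined by the formula of Theorem \ref{thm:ids}, whose proof does not use part 3. This proves part 3.
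\end{proof}

\subsection{Theorem \ref{thm:ids}}
Let $\mathfrak A$ be the $*$-algebra of bounded Borel families $A(q)$, $q\in\R^2$, that satisfy $A(q)T_G=T_GA(q+G)$ for all $G$. It contains $\hH$, $\hat J$ and the operators constructed above. It is closed under the Borel functional calculus and under polar decomposition. For self-adjoint $A\in\mathfrak A$, set $\nu(A):=\hT(1_{(-\infty,0)}(A))$. By Lemma \ref{lem:fiber}, $N(E)=\nu(\hH-E)$.

\begin{lemma}\label{lem:trace}
The functional $\hT$ is a trace on $\mathfrak A$. Moreover, the following hold.
\begin{enumerate}
\item If $A\le A'$, then $\nu(A')\le\nu(A)$. If $Y$ is invertible in $\mathfrak A$, then $\nu(Y^\dagger AY)=\nu(A)$.
\item $\nu$ is constant along norm-continuous paths of self-adjoint elements that are boundedly invertible on the range of a fixed projection of $\mathfrak A$ and vanish on its complement.
\item For every bounded Borel function $f$,
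\[
\hT(f(D_n))=\frac4{(2\pi)^2}\int_{|k|\le\delta_n}\tr f(Z^{-1}L_w(k))\,dk .
\]
The analogous formula holds for products of such functions with factors $\partial_{q_1}D_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the Hilbert--Schmidt norm,
\[
(2\pi)^2\hT(A^\dagger A)=\sum_j\sum_y\int_{\Gamma_j^*}\norm{A(q)_{y,o_j}}_{\rm HS}^2\,dq .
\]
By covariance, the term $y=(j,m)$ equals the term $y=(j,-m)$ for $A^\dagger$. The terms with $y$ in layer $j'$ add up to $\int_{\R^2}\norm{A(q)_{o_{j'},o_j}}_{\rm HS}^2dq$. The total is therefore unchanged when $A$ is replaced by $A^\dagger$, and so $\hT$ is a trace.

For part 1, suppose that $Y^\dagger AY\le A'$. Let $P$ and $P'$ be the negative spectral projections of $A$ and $A'$. For nonzero $u\in\Ran P'$, we have $\langle Yu,AYu\rangle<0$, so $PYu\ne0$. The polar decomposition of $PYP'$ then gives a partial isometry $U\in\mathfrak A$ with $U^\dagger U=P'$ and $UU^\dagger\le P$. Hence $\nu(A')\le\nu(A)$. Both claims follow from this.

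Part 2 follows from monotonicity, because shifting an invertible operator by less than its gap does not change its negative projection.

For part 3, let $\iota$ embed $\C^2$ at the site $o$. The partial isometry $\sum_{x\in S_n}\varphi_x(\cS_x\iota)^\dagger$ belongs to $\mathfrak A$. By cyclicity we may therefore replace each $\varphi_x$ by $\cS_x\iota$, which makes the operators site-diagonal. The site $o_j$ belongs to $S_n$ exactly when $q$ is within $\delta_n$ of $\pm K_j+\cR_j^*$. This gives four discs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ids}]
\textbf{I. The shape of $N$.} Given a small $E\neq0$, let $n$ be the largest integer with $|E|\le b\delta_n/2$. By \eqref{eq:FH} and Lemma \ref{lem:trace},
\begin{equation}\label{eq:count}
N(E_D+E)=\nu\big(Q_n(\hH-E_D)Q_n\big)+\nu(F_n(E)).
\end{equation}
Here we used that the $Q_n$ block has no spectrum between $E_D$ and $E_D+E$. The same formula holds with $E$ replaced by $0$ and the same $n$. For $|t|\le v\delta_n$, Lemma \ref{lem:trace} gives
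\[
\nu(D_n-t\Pi_n)=\frac12\hT(\Pi_n)+\frac{t|t|}{\pi v^2}.
\]
By \eqref{eq:limit} and monotonicity, $\nu(F_n(E))$ lies between the values of this expression at $t=E\pm C\delta_n^{3/2}$. Since $\delta_n$ is comparable to $|E|$, subtraction gives
\begin{equation}\label{eq:shape}
N(E_D+E)-N(E_D)=\frac{E|E|}{\pi v^2}+O(|E|^{5/2}).
\end{equation}

\medskip
\textbf{II. Reduction of the filling to the first scale.} It remains to show that $N(E_D)=\frac12\hT(1)$. By \eqref{eq:Hn}, the restriction of $F_n$ to $S_n\setminus S_{n+1}$ differs from $\bigoplus_xL_{w_n}(k_x)$ by less than the gap of the latter. Its value of $\nu$ is therefore $\frac12\hT(\Pi_n-\Pi_{n+1})$. We apply \eqref{eq:FH} to one shell at a time, and let $n\to\infty$ in \eqref{eq:count} with $E=0$. Since $\nu(F_n)\le\hT(\Pi_n)\to0$, this gives
\[
N(E_D)=\nu\big(Q_0(\hH-E_0)Q_0\big)+\tfrac12\hT(\Pi_0).
\]
We have replaced $E_D$ by $E_0$ using Lemma \ref{lem:trace}. It suffices to prove that the first term equals $\frac12\hT(Q_0)$.

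\medskip
\textbf{III. The filling at the first scale.} Fix a large constant $M'$, depending on $\beta$, and decrease $\eta_0$ if necessary. Say that two sites are linked if both have $d\le M'\eps$ and their distance is at most $\eps^{-1/2}$. At $q=K_1+\eps k$ with $|k|\le M'$, the sites linked to $o$ form the finite set
\[
X(k):=\{x:|k+p_x|\le M'\}.
\]
Thus linking divides $\{d\le M'\eps\}$ into finite clusters. Each $\varphi_x$ is supported in one cluster.

For $0\le t\le1$, define $\hH^t$ by multiplying by $t$ every interlayer block between unlinked sites. The proof of Lemma \ref{lem:gap} applies to $\hH^t$, with a smaller $c_1$. Indeed, \eqref{eq:Y} still holds. For a localized $u$ whose support meets $\{d\le M\eps\}$, we have $(\hH^t-\hH)Q_0u=O_\varrho(\eps e^{-cM'})\norm u$, which is negligible when $M'$ is large. By Lemma \ref{lem:trace}, we may therefore replace $\hH$ by $\hH^0$.

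The operator $A^0:=Q_0(\hH^0-E_0)Q_0$ is a direct sum of single sites and clusters. Each single site has signature zero, by Assumption \ref{ass:h}. Let $\mathsf s(k)$ be the signature of the block on $X(k)$. This block has a gap of order $\eps$. By Lemma \ref{lem:resid}, $\mathsf s(k)$ is therefore also the signature of the compression of $B(k)$ to $\ell^2(X(k))\cap\Ran Q_0$.

Here $Q_0$ removes $\Ran\varphi_y$ for the site $y$ with $|k+p_y|\le\beta$, if there is one. By Proposition \ref{prop:symB},
\[
\Ran\varphi_y=1_{|p_x-p_y|\le M_0}\ker B(-p_y).
\]
Hence $\cP$ maps the space $\ell^2(X(k))\cap\Ran Q_0$ onto the corresponding space at $-\mathfrak mk$. It reverses the sign of $B$, so $\mathsf s(-\mathfrak mk)=-\mathsf s(k)$.

Let $\mathcal B$ be the Wigner--Seitz cell of the lattice $\{m^\perp:m\in\cR^*\}$. By covariance under the translations $T_{\eps m^\perp}$, the integrals over $k$ of the $o_1$ and $o_2$ blocks of $\sgn A^0$ unfold into an integral over $\mathcal B$ of the trace over the whole cluster. The two valleys contribute equally, by the symmetry $U_{-I}$. Therefore
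\[
\hT(\sgn A^0)=\frac{2\eps^2}{(2\pi)^2}\int_{\mathcal B}\mathsf s(k)\,dk=0,
\]
because $\mathcal B$ is invariant under $-\mathfrak m$. Thus $\nu(A^0)=\frac12\hT(Q_0)$, as required.
\end{proof}

\subsection{Theorem \ref{thm:cond}}
\begin{proof}[Proof of Theorem \ref{thm:cond}]
We shift the energy so that $E_D=0$. The $\mathsf m$-measure of $I\times\R$ is at most $\sup_q\norm{\hat J}^2$ times the $dN$-measure of $I$. By \eqref{eq:shape}, the coordinate axes are therefore $\mathsf m$-null, and
\begin{equation}\label{eq:mbd}
\mathsf m([-t,t]^2)\le Ct^2\qquad\text{for all }t>0 .
\end{equation}

\textbf{I. Zero temperature.} Since $0\le f_T\le1$ and $|f_T'(E)|\le1/|E|$, the first factor in \eqref{eq:kubo} is at most $C/(|E|+|E'|)$, uniformly in $T$. This function is integrable by \eqref{eq:mbd}. The measure $\mathsf m$ is symmetric, because $\hT$ is a trace. Dominated convergence now gives
\begin{equation}\label{eq:T0}
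\varsigma_0(\Omega)=\int_{E<0<E'}\frac{2i\Omega}{t(\Omega^2-t^2)}\,d\mathsf m(E,E'),\qquad t:=E'-E .
\end{equation}

\textbf{II. The scaling limit of $\mathsf m$.} Let $s\downarrow0$, and choose $n$ so that $\delta_n$ is comparable to $s^{3/4}$. Then $\delta_n^{3/2}\ll s\ll\delta_n$. For fixed $\zeta\notin\R$, the estimates \eqref{eq:res}, \eqref{eq:limit}, \eqref{eq:W} and \eqref{eq:G} give
\[
(\hH/s-\zeta)^{-1}=W_n(D_n/s-\zeta)^{-1}W_n^\dagger+o(1),
\]
in norm and uniformly in $q$. The functions $(E-\zeta)^{-1}$ span a dense subspace of $C_0(\R)$. Hence
\begin{equation}\label{eq:func}
f(\hH/s)=W_nf(D_n/s)W_n^\dagger+o(1)\qquad\text{for all }f\in C_0(\R).
\end{equation}

Let $f_1,f_2\ge0$ be continuous and compactly supported. By \eqref{eq:shape} and Lemma \ref{lem:trace}, both $\hT(f_1(\hH/s))$ and $\hT(f_2(D_n/s))$ are $O(s^2)$. We use the inequality $|\hT(AA')|\le\sup_q\norm A\,\hT(A')$, valid for $A'\ge0$, three times. First we apply \eqref{eq:func} to $f_2$, then we apply it to $f_1$, and then we apply \eqref{eq:W}. With $D_n':=\partial_{q_1}D_n$, this gives
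\[
\hT\big(f_1(\hH/s)\hat Jf_2(\hH/s)\hat J\big)=\hT\big(f_1(D_n/s)D_n'f_2(D_n/s)D_n'\big)+o(s^2).
\]
The blocks of $D_n'$ are $\pm Z^{-1}L_w((1,0))$. After a change of phases, Lemma \ref{lem:trace} shows that the first term on the right equals, for small $s$,
\[
s^2\,\frac4{(2\pi)^2}\int_{\R^2}\tr\big[f_1(vL(k))\,v\sigma_1\,f_2(vL(k))\,v\sigma_1\big]\,dk .
\]
Thus the measures $\mathsf m_s:=s^{-2}\mathsf m(s\,\cdot)$ converge vaguely to a measure $\mathsf m_\infty$ carried by the lines $E'=\pm E$.

Let $P_\pm(k)$ be the spectral projections of $L(k)$. Then $\tr[P_-\sigma_1P_+\sigma_1]=k_2^2/|k|^2$. In the variable $t=E'-E=2v|k|$, the part of $\mathsf m_\infty$ in the quadrant $E<0<E'$ is therefore
\[
\frac4{(2\pi)^2}\,\pi v^2|k|\,d|k|=\frac{t\,dt}{4\pi}.
\]
The velocity has cancelled.

\textbf{III. The low-frequency limit.} Write $\Omega=s\Omega'$ with $|\Omega'|=1$ and $\Im\Omega'\ge c$. It suffices to consider sequences along which $\Omega'$ converges. Formula \eqref{eq:T0} is unchanged when $(\Omega,\mathsf m)$ is replaced by $(\Omega',\mathsf m_s)$, and its integrand is then bounded by $C/(t(1+t^2))$.

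The measures $\mathsf m_s$ satisfy \eqref{eq:mbd} with the same constant. By a dyadic decomposition, the regions $t<a$ and $t>1/a$ contribute $O(a)$, uniformly in $s$. The boundary of the remaining region is $\mathsf m_\infty$-null, so we may pass to the limit there. Letting $a\to0$, we conclude that
\[
\varsigma_0(\Omega)\longrightarrow\frac1{4\pi}\int_0^\infty\frac{2i\Omega'}{\Omega'^2-t^2}\,dt=\frac14 .\qedhere
\]
\end{proof}

\section{Examples of admissible angles and couplings}\label{app:ex}
\begin{proof}[Proof of Proposition \ref{prop:NR}]
Fix $R\in\cR\setminus\{0\}$ and $0<t\le1$. There are $O(|R|)$ lattice points within distance $1$ of the circle of radius $|R|$. Each of them is within distance $t$ of $\rot_\theta R$ for a set of $\theta$ of measure $O(t/|R|)$. Hence \eqref{eq:NR} fails at $R$ on a set of measure at most $Ce^{-\sqrt{|R|}}$. Summing over $|R|>1/(2\theta_0)$ proves the first claim.

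For the second claim, identify $\cR$ with $\mathbb Z[\omega]$. We use the following case of the theorem of Baker and W\"ustholz \cite{BW}. Let $\gamma\in\mathbb Q(\omega)\setminus\{0,1\}$, let $N\ge3$, and take the principal logarithm. If $N\log\gamma\neq i\pi$, then
\[
\log|N\log\gamma-i\pi|\ge-C\max\{1,\mathrm{ht}(\gamma),|\log\gamma|\}\log N,
\]
where $\mathrm{ht}$ is the logarithmic Weil height and $C$ is an absolute constant.

Suppose that $|e^{i\pi/N}R-R'|<e^{-\sqrt{|R|}}$ for some $R,R'\in\cR$ with $|R|>1/(2\eps)>N/(2\pi)$, where $N$ is large. Then $R'\ne R$, because $|e^{i\pi/N}R-R|>1/2$. The number $\gamma:=R'/R$ has height $O(\log|R|)$, and $|N\log\gamma-i\pi|\le Ce^{-\sqrt{|R|}}$. The left side is nonzero, since $e^{i\pi/N}\notin\mathbb Q(\omega)$. We obtain $\sqrt{|R|}\le C\log^2|R|$, which is false when $N$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sm}]
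By part 1 of Proposition \ref{prop:symB}, it suffices to check \eqref{eq:sm} when $|k|=\dist(k,\cK)$. By part 3 of that proposition, $\dim\ker B(0)\ge2$. Consequently, any Schur complement of $B(0)$ onto a two-dimensional space vanishes, and its existence implies that $\dim\ker B(0)=2$.

\begin{enumerate}
\item Let $V$ be the interlayer part of $B$, so that $\norm V\le|\alpha|\sup_r\norm{\mathfrak T(r)}$. Fix $a$ with $\norm V<a<|K|/3$. For $|k|\ge a$, we have $\norm{B(k)u}\ge(|k|-\norm V)\norm u$, which gives \eqref{eq:sm}.

For $|k|\le a$, take the Schur complement $F(k)$ onto the site $o$. The other sites satisfy $|k+p_x|\ge|K|-a$, so $\norm{\cG(k)}\le1/(|K|-2a)$. Since $F(0)=0$, the resolvent identity gives
\[
\norm{F(k)-L(k)}\le\frac{a^2}{(|K|-2a)^2}\,|k| .
\]
The coefficient is less than one. Hence $\norm{F(k)^{-1}}\le C/|k|$, and \eqref{eq:res} gives \eqref{eq:sm}.

\item We follow \cite{BEWZ}, and identify $\R^2$ with $\C$. When $g_0=0$, the operator $B(k)$ is off-diagonal in the sublattice index, with blocks $\mathcal D_\alpha+k$ and $(\mathcal D_\alpha+k)^\dagger$. Here $\mathcal D_\alpha=\mathcal D_0+\alpha\mathcal V$, where $\mathcal V$ is bounded and $\mathcal D_0$ is diagonal with the simple eigenvalues $p_x$.

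Allow $\alpha$ to be complex. The spectrum of $\mathcal D_\alpha$ is periodic under $\{m^\perp:m\in\cR^*\}$. By analytic Fredholm theory it is either discrete or all of $\C$, and the latter happens only for $\alpha$ in a discrete set $\mathcal A$. The real points of $\mathcal A$ are the magic values. On the connected set $\C\setminus\mathcal A$, the number of eigenvalues per period cell, counted with algebraic multiplicity, is locally constant. It equals two, its value at $\alpha=0$.

Let $\alpha\notin\mathcal A$ be real. For $k\in\cK$, we have $\ker B(k)\ne\{0\}$, and $\mathcal D_\alpha+k$ has index zero. Thus every point of $-\cK$ is an eigenvalue of $\mathcal D_\alpha$. There are two such points per cell, so they are algebraically simple and there are no other eigenvalues. It follows that $\dim\ker B(0)=2$ and that $\norm{(\mathcal D_\alpha+k)^{-1}}\le C/\dist(k,\cK)$.

\item Let $B'$ be the perturbed operator, and keep the basis $\varphi$ of Lemma \ref{lem:BM}. On a fixed complex ball around $k=0$, the Schur complement $f_{B'}(k,0)$ exists and is uniformly close to $f_B(k,0)$. Both functions vanish at $k=0$. By Cauchy's estimates, their difference on a smaller ball is at most a small multiple of $|k|$. Hence $\norm{f_{B'}(k,0)^{-1}}\le C/|k|$ on a fixed real neighborhood of $0$, and \eqref{eq:sm} holds there. Outside that neighborhood, $B(k)^{-1}$ is bounded and a Neumann series applies.\qedhere
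\end{enumerate}
\end{proof}

\begin{example}
Assumption \ref{ass:g} holds when $g_0$ and $g_1$ are real multiples of $\exp(-\gamma\sqrt{|r|^2+z_0^2})$ with $\gamma,z_0>0$. This profile is considered in \cite[Appendix B]{QKLW}.

It also holds when $\hat g_0$ and $\hat g_1$ are real multiples of
\[
e^{-p\cdot p}\,\frac{\sin\pi s}{1-s},\qquad s:=\frac{p\cdot p}{|K|^2}.
\]
Since $|K+m|^2/|K|^2$ is a positive integer for every $m\in\cR^*$, this choice gives exactly the three-term potential of \cite{BM}. In the chiral case, that potential has a real magic value \cite{WL}. Our theorems apply on both sides of it.
\end{example}

\end{document}
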